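\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{observation}[theorem]{Observation}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\cP}{\mathcal P}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\E}{\mathbb E}
\newcommand{\N}{\mathbb N}
\newcommand{\eps}{\varepsilon}
\newcommand{\ind}{\mathbf 1}

\title{Priors that are consistent at every point of a model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
By Doob's theorem, a posterior distribution finds the truth for almost every
member of a statistical model, where ``almost every'' refers to the prior. We
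ask whether the prior can be chosen so that there are no exceptions. The usual
route, through the prior mass of Kullback--Leibler neighborhoods, is not
available in general, even on a countable sample space.

We prove that every dominated i.i.d.\ model carries a prior whose posterior is
weakly consistent at every member, almost surely and exponentially fast. Any
given prior acquires this property when it is mixed with a suitable discrete
prior of arbitrarily small weight.

We also give necessary and sufficient conditions. Some prior selects the correct
one of countably many hypotheses at every member if and only if some test does.
In any separable metric, the rates at which a posterior can contract everywhere
with summable errors are, up to a constant factor, the rates at which an
estimator can converge with summable errors. In particular, contraction in
Hellinger distance requires only metric entropy, with no bracketing and no
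bound on likelihood ratios.
\end{abstract}

\section{Introduction}\label{s:intro}

A Bayesian statistician places a prior on a class $\cP$ of distributions and
updates it with independent draws from an unknown $P\in\cP$. The least one can
ask is that the posterior gather around $P$. Doob~\cite{Doob} showed that it
does, outside a set of prior probability zero. That set can be large.
Freedman~\cite{Fr63,Fr65} showed that on the natural numbers inconsistency is
the rule in the sense of category, and Diaconis and Freedman~\cite{DF} found it
for natural priors in a location problem.

The general positive theory starts with Schwartz~\cite{Sch}. The posterior is
consistent at $P$ if $P$ can be tested uniformly against the distributions far
from it, and if the prior charges every Kullback--Leibler neighborhood of $P$.
Her argument has been extended to Hellinger distance~\cite{BSW,Walker}, to
rates~\cite{GGV}, and to weaker conditions on the prior~\cite{Kleijn}. These
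theorems certify a prior that is already at hand. They do not say whether a
given model has a good prior. For the class of all distributions,
Freedman's tail-free priors~\cite{Fr63} are consistent everywhere, but they do
not live on a smaller model. As far as we know, the following question has
remained open: \emph{if the truth can be learned at every point of a model, can
it be learned there by Bayes' rule?}

We differ from this literature in two ways.

\paragraph{No condition on likelihood ratios}
The priors of Ghosal, Ghosh and van der Vaart~\cite{GGV} attain a rate
determined by \emph{bracketing} entropy. The estimators of Le~Cam~\cite{LC73}
and Birg\'e~\cite{Bi83} need only metric entropy. Baraud and Birg\'e~\cite{BB}
dispense with Kullback--Leibler conditions by replacing the posterior with
another random measure. For losses other than Hellinger distance, optimal priors
have been built for particular models~\cite{HRS}. We keep the ordinary
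posterior, we require the prior to live on the model, and we allow any
separable metric.

\paragraph{No exceptional set}
The closest earlier result is the strong form of Doob's theorem due to Ritov,
Bickel, Gamst and Kleijn~\cite{RBGK}. If a uniformly $\sqrt n$-consistent
estimator exists, then the posterior is $\sqrt n$-consistent on a set of prior
probability one. Our conclusions hold at every member of the model.

\paragraph{Formulation}
We fix a dominated class $\cP$ and a parameter $g$, which may be the
distribution itself, a real functional, or the label of a hypothesis. We look
for a single prior on $\cP$, chosen before the sample size is known, such that
the posterior law of $g$ concentrates at $g(P)$ whichever $P\in\cP$ is in force.
The speed of concentration may depend on $P$.

\paragraph{Pointwise convergence}
We take our method for reaching every $P$ from the work of Santhanam and
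Anantharam on insurability~\cite{SA}. They use a local condition to surround
each distribution with a zone on which one procedure works. The Lindel\"of
property reduces the zones to a countable list, and a summable error budget is
spread over the list and over the sample sizes. Every distribution lies in a
zone of finite index, so it is eventually served. We follow this plan and borrow
their terms \emph{deceptive}, \emph{zone} and \emph{centroid}. In their work the
budget bounds a probability of ruin. Here it assigns a finite \emph{price} to
each distribution, and the new step converts finite prices into a prior.

\paragraph{Complete classes and universal prediction}
That step is an approximate complete class theorem for squared error, in the
tradition of Wald~\cite{Wald}, which we prove with Ekeland's variational
principle~\cite{Eke}. A complete class theorem ordinarily controls a Bayes
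estimator and says nothing about the spread of the posterior. We apply it to the
problem of estimating the \emph{loss} of a given procedure, a problem studied
for other purposes in~\cite{John}. The Bayes estimate of that loss measures the
posterior spread.

Two other existence theorems for priors are related in spirit.
Ryabko~\cite{Rya} showed that when a class of finite-alphabet processes has a
consistent predictor for average logarithmic loss, some discrete Bayes mixture
is such a predictor. M\"uller and Norets~\cite{MN} obtained priors whose
credible sets have frequentist coverage on a finite parameter space. Neither
result gives concentration of the posterior.

\paragraph{Results}
Section~\ref{s:form} sets up the problem and Section~\ref{s:main} states the
theorems. Theorem~\ref{t:local} shows that, for a suitable prior, Schwartz's
testing condition suffices by itself. For the weak topology that condition
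always holds, so the answer to the question above is yes.
Theorem~\ref{t:iff} answers it for the choice among hypotheses, and for every
parameter up to any prescribed accuracy. Theorems~\ref{t:rate}
and~\ref{t:fixed} treat rates. Section~\ref{s:ex} gives examples, and
Sections~\ref{s:nec} and~\ref{s:suf} contain the proofs. What we do not settle
is stated in Section~\ref{s:end}.

\section{Precise formulation of the problem}\label{s:form}

Let $\cX$ be a Polish space. A \emph{model} is a nonempty set $\cP$ of Borel
probability measures on $\cX$. The observations $X_1,X_2,\dots$ are i.i.d.\
from some $P\in\cP$, and $X^n=(X_1,\dots,X_n)$. We write $\E_P$ for expectation
under $P$, $P^kf$ for $\E_Pf(X^k)$, and $\|P-Q\|=\sup_A|P(A)-Q(A)|$. The model
carries the Borel $\sigma$-field of this metric, and a \emph{prior} is a
probability measure on that $\sigma$-field.

A posterior is determined only up to null sets of the prior predictive law. To
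speak of its behavior under every $P\in\cP$, we need every $P$ to be absolutely
continuous with respect to that law. This forces the model to be dominated.
\emph{We therefore assume throughout that $\cP$ is dominated by a
$\sigma$-finite measure $\mu$.} Then $\cP$ is separable, since $L^1(\mu)$ is, and
the densities can be chosen jointly measurable in $(x,P)$~\cite[V.58]{DM}. Let
$p_{n,P}$ be the resulting product density of $P^n$.

For a nonzero finite measure $\Pi$ on $\cP$, put
\[
m_n(x)=\int p_{n,Q}(x)\,\Pi(dQ),\qquad
\Pi(dQ\mid x)=\frac{p_{n,Q}(x)\,\Pi(dQ)}{m_n(x)}.
\]
Rescaling $\Pi$ does not change the posterior. Since $m_n$ is integrable, it is
finite $\mu^n$-almost everywhere. Where $m_n$ is zero or infinite, we take the
posterior to be the normalized $\Pi$. We call $\Pi$ \emph{regular} if
$P^n(m_n>0)=1$ for all $n$ and all $P\in\cP$.

\begin{observation}\label{o:reg}
If $\Pi$ has an atom at each point of a dense sequence $Q_1,Q_2,\dots$ in $\cP$,
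then $\Pi$ is regular.
\end{observation}
\begin{proof}
The set $\{m_n=0\}$ is null for each $Q_j^n$, and
$\|P^n-Q_j^n\|\le n\|P-Q_j\|$.
\end{proof}

A \emph{parameter} is a Borel map $g$ from $\cP$ to a separable metric space
$(\cY,d)$. The \emph{stray mass} of the posterior is the random variable
\[
S_n(P,\eps)=\Pi\bigl(\{Q:\ d(g(Q),g(P))>\eps\}\mid X^n\bigr).
\]

\begin{definition}
A regular prior is \emph{$\eps$-consistent} for $g$ if, for every $P\in\cP$, we
have $S_n(P,\eps)\to0$ almost surely under $P$. It is \emph{consistent} for $g$
if it is $\eps$-consistent for every $\eps>0$.
\end{definition}

\begin{definition}
The parameter $g$ is \emph{estimable} if there are measurable maps
$T_n:\cX^n\to\cY$ such that, for every $P\in\cP$, $T_n(X^n)\to g(P)$ in
probability under $P$.
\end{definition}

Estimability is a frequentist property and has its own literature; see
\cite{LS,DP} and, for recent topological criteria for tests, \cite{BSGM}.

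\section{Statement of the main results}\label{s:main}

We first introduce the local condition and the notion of rate that we use.

\subsection{Deceptive distributions}

A distribution $P\in\cP$ is \emph{not deceptive} for $g$ if for every $\eps>0$
there are an integer $k\ge1$ and a measurable $f:\cX^k\to[0,1]$ such that
\begin{equation}\label{e:test}
P^kf<\tfrac14,\qquad\text{and}\qquad
Q^kf>\tfrac34\ \text{ for all $Q\in\cP$ with }d(g(Q),g(P))>\eps .
\end{equation}
Otherwise $P$ is \emph{deceptive}. This is Schwartz's testing condition. The
integer $k$ may depend on $P$ and $\eps$ in any way.

\subsection{Rates}

Let $(\eps_n)$ be a sequence of positive numbers. Estimators $(T_n)$ \emph{have
rate} $\eps_n$ if
\[
\sum_n P^n\bigl(d(T_n,g(P))>\eps_n\bigr)<\infty\quad\text{for every }P\in\cP .
\]
A regular prior \emph{has rate} $\eps_n$ if
\[
\sum_n \E_P\,S_n(P,\eps_n)^2<\infty\quad\text{for every }P\in\cP .
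\]
The second condition implies that $S_n(P,\eps_n)\to0$ almost surely under every
$P$. Neither sum has to be bounded over $\cP$.

\subsection{Necessary and sufficient conditions}

\begin{theorem}\label{t:local}
Suppose that no member of $\cP$ is deceptive for $g$. Then some prior is
consistent for $g$. Moreover, for every $P\in\cP$ and $\eps>0$ there is $c>0$
such that, almost surely under $P$,
\[
S_n(P,\eps)\le e^{-cn}\quad\text{for all large }n .
\]
Given any prior $\Pi_*$, such a prior can be found in the form
$(1-\eta)\Pi_*+\eta D$, with $D$ discrete and $\eta>0$ as small as we please.
\end{theorem}

\begin{corollary}\label{c:weak}
Every dominated model carries a prior whose posterior is weakly consistent at
every member, almost surely and exponentially fast. If $\cX$ is countable and
discrete, the same holds in total variation.
\end{corollary}

\begin{theorem}\label{t:iff}
A parameter $g$ is estimable if and only if, for every $\eps>0$, some prior is
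$\eps$-consistent for $g$. In particular, if $\cY$ is countable with the
discrete metric, then $g$ is estimable if and only if some prior is consistent
for $g$.
\end{theorem}

\begin{theorem}\label{t:rate}
If some estimators have rate $\eps_n$, then some prior has rate $2\eps_n$. If
some prior has rate $\eps_n$, then some estimators have rate $3\eps_n$.
\end{theorem}

The priors in Theorems~\ref{t:local}--\ref{t:rate} can be taken to be discrete.
They can also be taken arbitrarily close in total variation to any given prior.

When the prior is allowed to depend on the sample size, no summability is
needed, and the comparison holds point by point.

\begin{theorem}\label{t:fixed}
Fix $n$ and an estimator $T$ whose risk $R(P)=\E_P\,d(T(X^n),g(P))^2$ is finite
for every $P$. For each $\lambda>0$ there is a regular discrete prior such that
\[
\E_P\Bigl[\Bigl(\int d(g(Q),g(P))\,\Pi(dQ\mid X^n)\Bigr)^2\Bigr]
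\le 9\,\bigl(R(P)+\lambda\bigr)\quad\text{for every }P\in\cP .
\]
\end{theorem}

Thus any adaptation achieved by an estimator is also achieved by a posterior.

Theorems~\ref{t:rate} and~\ref{t:fixed} do not use independence. They hold for
any family of processes, indexed by a measurable space with measurable
singletons, whose laws at each sample size have jointly measurable densities
with respect to a $\sigma$-finite measure. The only change is in
Observation~\ref{o:reg}. There one uses, for each $n$, a countable subfamily
with the same null sets as the whole family~\cite{HS49}.

\section{Examples}\label{s:ex}

The first example shows that Corollary~\ref{c:weak} cannot be reached through
Schwartz's theorem. Her condition on the prior is used to guarantee that, almost
surely,
\begin{equation}\label{e:denom}
\liminf_n\ \frac1n\log\frac{m_n(X^n)}{p_{n,P}(X^n)}\ \ge\ 0 .
\end{equation}

\begin{example}[A model in which every prior violates \eqref{e:denom}]
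For $\theta\in\{\frac13,\frac23\}$ and a sequence $z=(z_1,z_2,\dots)$ of natural
numbers, let $P_{\theta,z}$ be the law of $(C,I,z_I)$. Here $C$ is a coin with
bias $\theta$, and $I$ is independent of $C$ and equals $i\ge1$ with probability
$2^{-i}$. Let $\cP$ be any set of these laws in which every $z$ occurs.

Given a prior, choose each $z_i$ so that the set
$\{P_{\theta',z'}\in\cP:z'_i=z_i\}$ has prior mass at most $\exp(-4^i)$. This is
possible because infinitely many disjoint sets are available. Take $\theta$ with
$P=P_{\theta,z}\in\cP$. The value $I=i$ is missing from the first $n=i2^i$ draws
with probability at most $e^{-i}$. So, almost surely, it is present for all
large $i$, and then
\[
m_n(X^n)/p_{n,P}(X^n)\le 2^n\exp(-4^i).
\]
The left side of \eqref{e:denom} is therefore $-\infty$. Nevertheless, by
Corollary~\ref{c:weak}, $\cP$ has a prior that is consistent in total variation
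at every member.
\end{example}

\begin{example}[Bayes factors]
Dembo and Peres~\cite{DP} showed that two families of laws on $\mathbb R^k$ can
be tested consistently if they lie in disjoint $F_\sigma$ sets of the weak
topology. This applies to a weakly closed hypothesis and its complement. Let
$\cP$ be the class of \emph{all} laws on $\mathbb R^2$ with a Lebesgue density,
and let the hypothesis be that the two coordinates are independent. By
Theorem~\ref{t:iff}, there is a prior under which the posterior probability of
independence tends almost surely to $1$ at every independent law, and to $0$ at
every dependent law. No smoothness or tail condition is involved.
\end{example}

\begin{example}[Hellinger rates without bracketing]
Let $h$ denote Hellinger distance. The theory of Le~Cam and
Birg\'e~\cite{LC73,Bi83,Bi06} provides a universal constant $M$ with the
following property. If $n\eps^2\ge1$ and $\cP$ can be covered by
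$\exp(n\eps^2)$ Hellinger balls of radius $\eps$, then some estimator satisfies
\[
\sup_{P\in\cP}P^n\bigl(h(T_n,P)>M\eps\bigr)\le\exp(-2n\eps^2).
\]
Suppose that the covering condition holds with $\eps=\eps_n$ and that
$n\eps_n^2\ge\log n$, for all large $n$. These errors are then summable. By
Theorem~\ref{t:rate}, a single prior on $\cP$ has Hellinger rate $2M\eps_n$ at
every member.
\end{example}

\begin{example}[Total variation]\label{x:tv}
Let $g(P)=P$, with the total variation metric. Apply Lemma~\ref{l:yat} to the
first $n$ terms of a dense sequence in $\cP$, with $t=n^{-1/4}$. This shows that
$g$ is estimable. Hence every dominated model has, for each $\eps>0$, a prior
that is $\eps$-consistent in total variation.

Now suppose that $\cP$ is the union of totally bounded sets
$K_1\subset K_2\subset\cdots$. Let $j(n)\to\infty$ so slowly that, for large
$n$, the set $K_{j(n)}$ has a $1/j(n)$-net of at most $n$ points. Applied to
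these nets, Lemma~\ref{l:yat} gives estimators with rate $3/j(n)+2n^{-1/4}$. By
Theorem~\ref{t:rate}, a single prior is consistent in total variation at every
member.
\end{example}

\begin{example}[Root-$n$ parameters]
Suppose that $\E_P\,d(T_n,g(P))^2\le C^2/n$ for all $P$ and $n$.
Theorem~\ref{t:fixed}, with $\lambda=1/n$, gives priors depending on $n$ whose
posteriors contract at rate $n^{-1/2}$ uniformly over $\cP$. For a single prior,
split the sample into $B=\lceil16\log n\rceil$ blocks of size
$k=\lfloor n/B\rfloor$. Lemma~\ref{l:med}, with $r=2C/\sqrt k$, gives estimators
that err by more than $6C/\sqrt k$ with probability at most $n^{-2}$. By
Theorem~\ref{t:rate}, one prior has rate $O(\sqrt{\log n/n})$ at every member.
\end{example}

\section{Necessary condition}\label{s:nec}

This section passes from priors to estimators. The first step is standard; see
\cite[Theorem 2.5]{GGV}.

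Fix a prior, a number $\eps>0$, and a dense sequence $y_1,y_2,\dots$ in $\cY$.
Let $T_n$ be the first $y_j$ for which $\{Q:d(g(Q),y_j)\le2\eps\}$ has posterior
mass greater than $1/2$. If there is none, let $T_n=y_1$. We claim that
\begin{equation}\label{e:center}
S_n(P,\eps)<\tfrac12\quad\Longrightarrow\quad d(T_n,g(P))\le3\eps .
\end{equation}
Indeed, when $S_n(P,\eps)<1/2$, every $y_j$ within $\eps$ of $g(P)$ qualifies.
The set belonging to the selected point and the set
$\{Q:d(g(Q),g(P))\le\eps\}$ both have mass greater than $1/2$. They therefore
intersect, which proves \eqref{e:center}.

\begin{proof}[Proof of the second assertion of Theorem~\ref{t:rate}]
Use the construction above with $\eps=\eps_n$. By \eqref{e:center} and Markov's
inequality,
\[
P^n\bigl(d(T_n,g(P))>3\eps_n\bigr)\le4\,\E_PS_n(P,\eps_n)^2 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of the ``if'' part of Theorem~\ref{t:iff}]
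For each $k\ge1$, a $2^{-k}$-consistent prior yields estimators $T_n^k$. Under
every $P$, almost surely, $d(T^k_n,g(P))\le3\cdot2^{-k}$ for all large $n$. Let
$K_n$ be the largest $k\le n$ such that
\[
d(T_n^j,T_n^{j+1})\le6\cdot2^{-j}\quad\text{for all }1\le j<k .
\]
Fix $k$. Almost surely, for all large $n$, we have $K_n\ge k$, and hence
\[
d(T_n^{K_n},g(P))\le3\cdot2^{-k}+\sum_{j\ge k}6\cdot2^{-j}=15\cdot2^{-k}.
\]
So $T_n^{K_n}\to g(P)$ almost surely.
\end{proof}

\section{Sufficient condition}\label{s:suf}

We now construct priors. Section~\ref{ss:top} replaces the tests in
\eqref{e:test} by a countable list. Section~\ref{ss:price} turns any countable
list of frequentist guarantees of finite total price into a prior.
Section~\ref{ss:proofs} completes the proofs.

\subsection{Quantizing the model}\label{ss:top}

Suppose that no member of $\cP$ is deceptive. For $P\in\cP$ and an integer
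$r\ge1$, take $(k,f)$ as in \eqref{e:test} with $\eps=1/r$. The \emph{zone} with
\emph{centroid} $P$ and accuracy $1/r$ is
\[
\{Q\in\cP:\ Q^kf<\tfrac14\}.
\]
It contains $P$, and it is open because $Q\mapsto Q^kf$ is continuous. A
separable metric space is Lindel\"of, so for each $r$ countably many zones of
accuracy $1/r$ cover $\cP$.

List the selected zones, for all $r$ together, as $Z_1,Z_2,\dots$. Write $P_j$,
$r_j$, $k_j$ and $f_j$ for the data of $Z_j$, and put
\[
V_j=\{Q\in\cP:\ Q^{k_j}f_j>\tfrac34\}.
\]
By \eqref{e:test}, every $Q\notin V_j$ satisfies $d(g(Q),g(P_j))\le1/r_j$. This
applies in particular to the members of $Z_j$. The triangle inequality gives
\begin{equation}\label{e:zone}
P\in Z_j\quad\Longrightarrow\quad
\{Q:\ d(g(Q),g(P))>2/r_j\}\subset V_j .
\end{equation}

\subsection{From a finite price to a prior}\label{ss:price}

A \emph{system of losses} is a countable family of measurable functions
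$\ell_i:\cX^{n(i)}\times\cP\to[0,\infty)$. Several of them may have the same
sample size $n(i)$. The \emph{price} of $P$ is
\[
\Lambda(P)=\sum_i\E_P\,\ell_i(X^{n(i)},P)^2 ,
\]
which is a measurable function of $P$. Given $\Pi$, the posterior expected
losses are
\[
s_i(x)=\int\ell_i(x,Q)\,\Pi(dQ\mid x).
\]
We write $|\nu|$ for the total variation norm of a finite signed measure. For a
nonnegative measure this is its total mass.

We use Ekeland's principle in the following form~\cite{Eke}. Let $(V,\rho)$ be a
complete metric space, let $\Phi:V\to[0,\infty]$ be lower semicontinuous, let
$\Phi(v_0)<\infty$, and let $\lambda>0$. Then there is $v\in V$ such that
\begin{equation}\label{e:eke}
\Phi(v)+\lambda\rho(v,v_0)\le\Phi(v_0),\qquad
\Phi(u)\ge\Phi(v)-\lambda\rho(u,v)\quad\text{for all }u\in V .
\end{equation}

\begin{proposition}\label{p:key}
Suppose that $\Lambda(P)<\infty$ for every $P\in\cP$. Let $\Pi_0$ be a regular
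finite measure with $\int\Lambda\,d\Pi_0<\infty$, and let $\lambda>0$. Then
there is a discrete measure $\nu\ge0$, with
$|\nu|\le\lambda^{-1}\int\Lambda\,d\Pi_0$, such that $\Pi=\Pi_0+\nu$ satisfies
\begin{equation}\label{e:key}
\sum_i\E_P\bigl(s_i(X^{n(i)})-\ell_i(X^{n(i)},P)\bigr)^2\le\Lambda(P)+\lambda
\quad\text{for every }P\in\cP .
\end{equation}
\end{proposition}

\begin{proof}
Let $V$ be the set of finite nonnegative measures on $\cP$ that are carried by a
countable set, with the metric $|\nu-\nu'|$. It is the positive cone of
$\ell^1(\cP)$, so it is complete. For $\nu\in V$ define
\[
m_i^\nu(x)=\int p_{n(i),Q}(x)\,(\Pi_0+\nu)(dQ),\qquad
b_i^\nu(x)=\int\ell_i(x,Q)\,p_{n(i),Q}(x)\,(\Pi_0+\nu)(dQ).
\]
Let $G_i=\{x:m_i^0(x)>0\}$. Since $\Pi_0$ is regular, $P^{n(i)}(G_i)=1$ for
every $P$. For each $\nu$, we have $0<m_i^\nu<\infty$ almost everywhere on
$G_i$. Put
\begin{equation}\label{e:phi}
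\Phi(\nu)=\sum_i\int_{G_i}\frac{(b_i^\nu)^2}{m_i^\nu}\,d\mu^{n(i)} .
\end{equation}
The Cauchy--Schwarz inequality gives $\Phi(0)\le\int\Lambda\,d\Pi_0$, and $\Phi$
is lower semicontinuous by Lemma~\ref{l:lsc}. Let $\nu$ be the point supplied by
\eqref{e:eke} with $v_0=0$. The first inequality in \eqref{e:eke} shows that
$\Phi(\nu)<\infty$ and gives the stated bound on $|\nu|$.

Fix $P\in\cP$ and $t>0$, and consider the effect of adding an atom of mass $t$
at $P$. For a given $i$, write
\[
m=m_i^\nu,\qquad b=b_i^\nu,\qquad s=s_i=b/m,\qquad
p=p_{n(i),P},\qquad \ell=\ell_i(\cdot,P).
\]
All of these are finite almost everywhere on $G_i$. The new atom replaces $m$ by
$m+tp$ and $b$ by $b+tp\ell$. The decomposition of a weighted second moment into
a squared mean and a variance gives the identity
\[
\frac{(b+tp\ell)^2}{m+tp}+tp\,\frac{m}{m+tp}\,(s-\ell)^2
=\frac{b^2}{m}+tp\,\ell^2 .
\]
Every term is nonnegative. Integrating over $G_i$ and summing over $i$, we get
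\[
\Phi(\nu+t\delta_P)
+t\sum_i\E_P\Bigl[\frac{m_i^\nu}{m_i^\nu+tp_{n(i),P}}\,(s_i-\ell_i)^2\Bigr]
=\Phi(\nu)+t\Lambda(P).
\]
The right side is finite. The second inequality in \eqref{e:eke} gives
$\Phi(\nu+t\delta_P)\ge\Phi(\nu)-\lambda t$. Hence
\[
\sum_i\E_P\Bigl[\frac{m_i^\nu}{m_i^\nu+tp_{n(i),P}}\,(s_i-\ell_i)^2\Bigr]
\le\Lambda(P)+\lambda .
\]
As $t\downarrow0$, the fraction increases to $1$ almost surely. Monotone
convergence gives \eqref{e:key}.
\end{proof}

Write $\ell_i$ for $\ell_i(X^{n(i)},P)$. Since
$s_i+\ell_i=(s_i-\ell_i)+2\ell_i$, Minkowski's inequality and \eqref{e:key} give
the form that we shall use:
\begin{equation}\label{e:use}
\sum_i\E_P\,(s_i+\ell_i)^2\le9\,\bigl(\Lambda(P)+\lambda\bigr)
\quad\text{for every }P\in\cP .
\end{equation}

\paragraph{The starting measure}
Let $Q_1,Q_2,\dots$ be dense in $\cP$, and put
\[
D_0=\sum_j\frac{2^{-j}}{1+\Lambda(Q_j)}\,\delta_{Q_j}.
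\]
This measure is regular by Observation~\ref{o:reg}, and
$\int\Lambda\,dD_0\le1$. There are three useful choices of $\Pi_0$.
\begin{enumerate}
\item[(a)] Take $\Pi_0=D_0$. After normalization we obtain a regular discrete
prior that satisfies \eqref{e:use}, for any prescribed $\lambda>0$.
\item[(b)] Given a prior $\Pi_*$, take the restriction of $\Pi_*$ to
$\{\Lambda\le K\}$ and add $\delta D_0$. Choose $K$ large, $\delta$ small, and
then $\lambda$ large. The resulting prior is as close to $\Pi_*$ in total
variation as we please.
\item[(c)] If $\Lambda$ is bounded, take $\Pi_0=\Pi_*+\delta D_0$. The resulting
prior is $(1-\eta)\Pi_*+\eta D$ with $D$ discrete. The weight $\eta$ is small
when $\delta$ is small and $\lambda$ is large.
\end{enumerate}
These give the statements about the choice of prior in Section~\ref{s:main}. It
remains to exhibit, for each theorem, a system of losses of finite price.

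\subsection{Proofs of the theorems}\label{ss:proofs}

\begin{proof}[Proof of Theorem~\ref{t:local}]
We use the zones of Section~\ref{ss:top}.

\emph{The losses.} For $j\ge1$ and $n\ge k_j$, let $B=\lfloor n/k_j\rfloor$. Let
$\bar f_{j,n}$ be the average of $f_j$ over the first $B$ disjoint blocks of
$k_j$ observations. Define
\[
\ell_{j,n}(x,Q)=\sqrt{w_{j,n}}\;\ind\{\bar f_{j,n}(x)\le\tfrac12\}\;
\ind\{Q\in V_j\},
\qquad w_{j,n}=\frac{e^{B/16}}{2^jk_j}.
\]
Thus $Q$ incurs a loss when the data point to the zone $Z_j$ although $Q$ lies
in $V_j$.

\emph{The price is bounded.} For $Q\in V_j$, Hoeffding's inequality gives
$Q^n(\bar f_{j,n}\le\frac12)\le e^{-B/8}$. Each value of $B$ arises from exactly
$k_j$ values of $n$. So for every $Q\in\cP$,
\[
\Lambda(Q)\le\sum_j2^{-j}\sum_{B\ge1}e^{-B/16}\le16 .
\]
Let $\Pi$ be given by Proposition~\ref{p:key}, with choice (a) or (c).

\emph{The posterior concentrates.} Fix $P\in\cP$ and $\eps>0$. Choose $j$ with
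$P\in Z_j$ and $2/r_j\le\eps$. By \eqref{e:use}, $\sum_ns_{j,n}^2$ has finite
expectation under $P$, so $s_{j,n}\to0$ almost surely. Since
$P^{k_j}f_j<\frac14$, the strong law shows that, almost surely,
$\bar f_{j,n}\le\frac12$ for all large $n$. For such $n$, \eqref{e:zone} gives
\[
S_n(P,\eps)\le\Pi(V_j\mid X^n)=\frac{s_{j,n}}{\sqrt{w_{j,n}}}
=o\bigl(e^{-n/(32k_j)}\bigr).
\]
The theorem follows with $c=1/(32k_j)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:weak}]
Let $g(P)=P$, and let $d$ metrize weak convergence. Given $P$ and $\eps$, there
are continuous functions $\phi_1,\dots,\phi_L:\cX\to[0,1]$ and a number
$\delta>0$ such that $d(Q,P)>\eps$ implies $|Q\phi_l-P\phi_l|\ge\delta$ for some
$l$. Let $f(X^k)$ be the indicator that, for some $l$, the empirical mean of
$\phi_l$ differs from $P\phi_l$ by at least $\delta/2$. By Hoeffding's
inequality, both error probabilities are at most $2Le^{-k\delta^2/2}$. So
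\eqref{e:test} holds for large $k$, no member is deceptive, and
Theorem~\ref{t:local} applies. On a countable discrete space, the weak and total
variation topologies coincide.
\end{proof}

\begin{proof}[Proof of the first assertion of Theorem~\ref{t:rate}]
Let $(T_n)$ have rate $\eps_n$, and put
\[
\ell_n(x,Q)=\ind\{d(T_n(x),g(Q))>\eps_n\}.
\]
The definition of rate says exactly that every price is finite. Let $\Pi$ be
given by Proposition~\ref{p:key}. If $d(g(Q),g(P))>2\eps_n$, then at least one
of $g(Q)$ and $g(P)$ is farther than $\eps_n$ from $T_n$. Hence
\[
S_n(P,2\eps_n)\le s_n(X^n)+\ell_n(X^n,P),
\]
and \eqref{e:use} completes the proof.
\end{proof}

\begin{proof}[Proof of the ``only if'' part of Theorem~\ref{t:iff}]
Let $(T_k)$ be consistent in probability, and fix $\eps>0$. From $n$
observations, form $B=\lfloor\sqrt n\rfloor$ disjoint blocks of size $B$. Apply
$T_B$ to each block, and let $T_n'$ be the median of the results in the sense of
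Lemma~\ref{l:med}. (Blocks are used in the same way to strengthen tests
in~\cite{Nob}.)

Each $P$ has an entry time, depending on $P$, after which
$P^B(d(T_B,g(P))>\eps/6)\le1/4$. From then on,
\[
P^n\bigl(d(T_n',g(P))>\eps/2\bigr)\le e^{-\lfloor\sqrt n\rfloor/8}.
\]
These bounds are summable, and only finitely many sample sizes precede the entry
time. So $(T_n')$ has the constant rate $\eps/2$. By Theorem~\ref{t:rate}, some
prior has the constant rate $\eps$, and that prior is $\eps$-consistent.

For the discrete metric, a $\frac12$-consistent prior is consistent. This gives
the last sentence of the theorem.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:fixed}]
Use the single loss $\ell(x,Q)=d(T(x),g(Q))$, whose price is $R$, together with
choice (a). By the triangle inequality,
\[
\int d(g(Q),g(P))\,\Pi(dQ\mid X^n)\le s(X^n)+\ell(X^n,P).
\]
Now apply \eqref{e:use}.
\end{proof}

\section{Concluding remarks}\label{s:end}

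For weak consistency, for the choice among hypotheses, and for rates with
summable errors, Bayes' rule is as capable as any other procedure in a dominated
model. In these problems a failure of the posterior is a defect of the prior,
and an arbitrarily small change of the prior removes it. The change is tailored
to the model and to the parameter. Our argument proves that it exists, and we
make no claim that it can be computed efficiently.

Two questions remain open. First, in Theorem~\ref{t:iff} the prior depends on
$\eps$. One prior serves all $\eps$ if no member is deceptive, if the parameter
is discrete, or if some estimators have a rate tending to zero. We have not
proved this for every estimable parameter. The obstacle is that the prices of
one distribution at successive accuracies may grow too fast to be summed with
weights fixed in advance. In particular, total variation consistency in an
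arbitrary dominated model is obtained here only up to a prescribed $\eps$.

Second, a prior that does not depend on $n$ loses a factor $\sqrt{\log n}$ in
our result for root-$n$ parameters. We do not know whether some loss is
unavoidable in general.

\section*{Appendix}

\begin{lemma}\label{l:lsc}
The functional $\Phi$ in \eqref{e:phi} is lower semicontinuous on $V$.
\end{lemma}
\begin{proof}
Let $\nu_k\to\nu$ in $V$. Pass to a subsequence along which $\Phi(\nu_k)$ tends
to its lower limit. For each $i$,
\[
\int|m_i^{\nu_k}-m_i^\nu|\,d\mu^{n(i)}\le|\nu_k-\nu|\to0 .
\]
By a diagonal argument, we may therefore assume that $m_i^{\nu_k}\to m_i^\nu$
almost everywhere for all $i$. The mass of each atom converges, so Fatou's lemma
for sums gives $b_i^\nu\le\liminf_kb_i^{\nu_k}$ everywhere. Since
$0<m_i^\nu<\infty$ almost everywhere on $G_i$, it follows that
\[
\frac{(b_i^\nu)^2}{m_i^\nu}\le\liminf_k\frac{(b_i^{\nu_k})^2}{m_i^{\nu_k}}
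\quad\text{almost everywhere on }G_i .
\]
Fatou's lemma, applied to the integrals and to the sum over $i$, gives
$\Phi(\nu)\le\liminf_k\Phi(\nu_k)$.
\end{proof}

The next two lemmas are known, and we include their short proofs. The first is
the median trick in a metric space; see~\cite{HS16}. Given points
$Y_1,\dots,Y_B$ of $\cY$, let $\rho_j$ be the least radius such that the closed
ball about $Y_j$ contains more than half of the points. The \emph{median} is the
first $Y_j$ for which $\rho_j$ is smallest.

\begin{lemma}\label{l:med}
Let $Y_1,\dots,Y_B$ be independent, and suppose that each is farther than $r$
from a fixed point $y$ with probability at most $1/4$. Then their median is
farther than $3r$ from $y$ with probability at most $e^{-B/8}$.
\end{lemma}
\begin{proof}
By Hoeffding's inequality, outside an event of probability at most $e^{-B/8}$,
more than half of the points lie within $r$ of $y$. Each of these points has
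$\rho_j\le2r$. The ball of radius $2r$ about the median therefore contains more
than half of all the points, and so it contains one that is within $r$ of $y$.
\end{proof}

The second is the minimum distance estimator of Yatracos~\cite{Yat}.

\begin{lemma}\label{l:yat}
Given $Q_1,\dots,Q_N\in\cP$, there is an estimator $T$, with values among them,
such that for every $P\in\cP$ and $t>0$,
\[
P^n\Bigl(\|T-P\|>3\min_j\|Q_j-P\|+2t\Bigr)\le2N^2e^{-2nt^2}.
\]
\end{lemma}
\begin{proof}
For $j,l\le N$, let $A_{jl}$ be the set on which the density of $Q_j$ exceeds
that of $Q_l$. Put $\|Q-Q'\|_*=\max_{j,l}|Q(A_{jl})-Q'(A_{jl})|$. This is at
most $\|Q-Q'\|$, with equality when $Q$ and $Q'$ are among the candidates. Let
$\hat P$ be the empirical measure, and let $T$ be the first candidate that
minimizes $\|Q_j-\hat P\|_*$. For every $j$,
\[
\|T-Q_j\|=\|T-Q_j\|_*\le2\|Q_j-\hat P\|_*\le2\|Q_j-P\|+2\|P-\hat P\|_* .
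\]
Hence $\|T-P\|\le3\|Q_j-P\|+2\|P-\hat P\|_*$. Hoeffding's inequality and a union
bound over the sets $A_{jl}$ complete the proof.
\end{proof}

\end{document}
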